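\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title[Strong solutions of the one-phase Muskat problem]{Global strong solutions of the one-phase Muskat problem with measurable initial data}
\author{Claude}
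\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the free surface of a Darcy fluid under gravity, in any dimension. We prove that a periodic measurable graph launches a solution if and only if its negative part is integrable. The solution is then global, unique among weak solutions, and strong: the velocities of the fluid and of the surface are bounded at every positive time. The same holds for every bounded graph $f_0$ over $\R^d$, with vertical velocity between $-1$ and $12\osc f_0/t$. The surface is analytic for $t>\osc f_0$. This time is optimal, and the result confirms a conjecture of Alazard and Koch. For continuous data we locate the singularities at earlier times, and for Lipschitz data we find the optimal rate at which the velocity can blow up as $t\to0$.
\end{abstract}

\maketitle

\section{Introduction}

An incompressible fluid seeping through a homogeneous porous medium under gravity obeys Darcy's law. With the physical constants scaled out, the velocity $u$ and the pressure $p$ satisfy
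\begin{equation}\label{Darcy}
u=-\na p-e,\qquad \na\cdot u=0\qquad\text{in }\Omega_{f(t)}=\{(x,y)\in\R^d\times\R:\ y<f(x,t)\},
\end{equation}
where $e=(0,1)$ and $d\ge1$. The free boundary is transported by $u$, and $p$ vanishes on it. This is the one-phase Muskat problem. In terms of the Dirichlet-Neumann operator $G(f)$ of $\Omega_f$, it reads
\begin{equation}\label{Muskat}
\p_tf=-G(f)f,\qquad f|_{t=0}=f_0.
\end{equation}

Problem \eqref{Muskat} is locally well-posed in $H^s$ for $s>1+d/2$ \cite{AMS,NP}. Global strong solutions of arbitrary size were first obtained by Dong, Gancedo and Nguyen \cite{DGN}. For $d=1$ and periodic Lipschitz $f_0$, they constructed a Lipschitz solution with $\p_tf\in L^\infty_tL^2_x$ and proved that it is unique as a viscosity solution. In \cite{DGN3} they treated $d=2$, with $\p_tf\in L^\infty_tL^{2+\delta}_x$. Both proofs use layer potentials and depend on the Lipschitz bound.

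Rougher data have been handled with weaker notions of solution. Schwab, Tu and Turanova \cite{STT} proved well-posedness of viscosity solutions for bounded uniformly continuous data in all dimensions. Alazard and Koch \cite{AK} used an obstacle problem to construct a contraction semi-flow on bounded lower semicontinuous graphs, and on more general domains. It is noted in \cite{STT} that the two notions were not known to agree for rough data. To our knowledge it was also unknown, beyond the Lipschitz class, whether $\p_tf$ is a function rather than a measure.

Concerning regularity, solutions are globally smooth for $f_0\in H^s$, $s>1+d/2$ \cite{AK}. Lipschitz surfaces of small slope are smoothed at once \cite{CJK,AK}, and \cite{CJK} also determines the order of magnitude of their speed. Acute corners, on the other hand, persist for a while \cite{KLV,CK,APW,AK}. Alazard and Koch proved that a surface starting in a horizontal strip of width $H$ is analytic after a time $KH$, where $K$ is a geometric constant, and conjectured that one can take $K=1$ (this is $\kappa=2$ in their notation).

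We address two questions: 1) Which graphs launch a strong solution? 2) Where and when is that solution smooth?

For a measurable $f$ bounded from below, the pressure $p_f$ is the Green function of $\Omega_f$ with pole at $y=-\infty$, extended by zero, and $1-G(f)f$ is the projection to $\R^d$ of the measure $\Delta p_f$. A \emph{weak solution} is a family of graphs, bounded from below at positive times, whose fluid domains obey the continuity equation in the sense of distributions. Precise definitions are in Section \ref{sec:DN}. Our main result answers the first question.

\begin{theo}\label{theo:main}
Let $d\ge1$ and let $f_0:\R^d\to\R$ be measurable. If $f_0$ is periodic, then a weak solution with initial data $f_0$ exists on some time interval if and only if $\max\{-f_0,0\}\in L^1(\T^d)$. In that case, and also for every $f_0\in L^\infty(\R^d)$, the weak solution is global and unique, and it has the following properties.
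\begin{itemize}
\item[(i)] For each $t_0>0$, $\p_tf$ and the fluid velocity $u$ are bounded for $t\ge t_0$. At every $t>0$ the derivative $\p_tf(t)$ exists in the weak* topology of $L^\infty(\R^d)$, and \eqref{Muskat} holds in $L^\infty(\R^d)$.
\item[(ii)] If $f_0$ is bounded, then for all $t>0$
\begin{equation}\label{mainbound}
-1\le\p_tf\le\frac{12\osc f_0}{t},\qquad |u|\le C(d)\Big(1+\frac{\osc f_0}{t}\Big).
\end{equation}
\item[(iii)] The map $f_0\mapsto f(t)$ does not increase distances in $L^\infty(\R^d)$ nor, for periodic data, in $L^1(\T^d)$.
\end{itemize}
\end{theo}

The order $\osc f_0/t$ in \eqref{mainbound} cannot be improved as $t/\osc f_0\to0$ (Remark \ref{rema:sharp}). We have not determined the best constant. For bounded lower semicontinuous data, the semi-flow and property (iii) are due to \cite{AK}.

\begin{rema}
Let $f_0$ be periodic with Lipschitz constant $L$. Then $f(t)$ is $L$-Lipschitz by (iii), and $1+\p_tf$ is the density of its harmonic measure, with mean one. Dahlberg's reverse H\"older inequality \cite{Dah} therefore bounds $\p_tf$ in $L^\infty((0,\infty);L^{2+\delta}(\T^d))$ for some $\delta=\delta(d,L)>0$. So the strong solutions of \cite{DGN,DGN3} exist in every dimension. By Lemma \ref{lemm:cont} they are unique among all bounded continuous distributional solutions of \eqref{Muskat}, and not only as viscosity solutions.
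\end{rema}

The next two theorems concern the second question.

\begin{theo}\label{theo:reg}
Let $f_0$ be bounded and uniformly continuous. Then $f$ is continuous on $\R^d\times[0,\infty)$ and is the viscosity solution of \cite{DGN,STT}. Each $x$ has a waiting time $\tau(x)\in[0,f_0(x)-\inf f_0]$ with the following properties.
\begin{itemize}
\item[(i)] If $0\le t<\tau(x)$, then $f(x,t)=f_0(x)-t$, the pressure gradient vanishes at $(x,f(x,t))$, and $f(\cdot,t)$ is not differentiable at $x$.
\item[(ii)] The set $\{(x,t):t>\tau(x)\}$ is open. On it, $f$ is $C^1$, is real analytic in $x$, and solves \eqref{Muskat} classically.
\end{itemize}
\end{theo}

Thus no singularity is ever created. If $f_0$ is differentiable at $x$, then $f(\cdot,t)$ is analytic near $x$ for all $t>0$. We make no claim about regularity at the single instant $t=\tau(x)$.

\begin{theo}\label{theo:time}
If $f_0\in L^\infty(\R^d)$, then $f(\cdot,t)$ is real analytic for all $t>\osc f_0$. More generally, let the initial domain be any measurable set $A$ with $\{y<0\}\subset A\subset\{y<H\}$. Then for all $t>H$ the fluid domain of the variational solution is the subgraph of a real analytic function.

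Conversely, for $0<t<H$ there is a periodic Lipschitz $f_0$ with $\osc f_0=H$ such that $f(\cdot,t)$ is not differentiable at $0$.
\end{theo}

This proves the conjecture of \cite{AK} and shows that its constant is the best possible. Finally, we sharpen \eqref{mainbound} for Lipschitz data. Given $L>0$, let $\alpha\in(0,1)$ be the degree of the positive homogeneous harmonic function in the cone $\{y<L|x|\}$ that vanishes on its boundary.

\begin{theo}\label{theo:Lip}
If $f_0\in W^{1,\infty}(\R^d)$ and $\|\na f_0\|_{L^\infty}\le L$, then
\[
\|\p_tf(t)\|_{L^\infty}\le C(d,L)\Big(1+\frac{\osc f_0}{t}\Big)^{\beta},\qquad \beta=\frac{1-\alpha}{2-\alpha}.
\]
The exponent cannot be lowered. For $d=1$ it equals $2\arctan L/(\pi+4\arctan L)$.
\end{theo}

Our starting point is the transformation of Baiocchi \cite{Bai}, applied to Hele-Shaw flow in \cite{EJ} and to the present problem in \cite{AK}. In a freely falling frame, the time integral $w$ of the pressure solves an obstacle problem. The new ingredient is a comparison between the time derivative and the vertical derivative of $w$.

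Suppose $0\le f_0\le H$. A reflection shows that $-\p_yw\ge t/2$ on the plane $\{y=0\}$, whatever the shape of the surface. On the same plane $\p_tw\le H+t$. Hence waiting for a short time $h$ increases $w$ there by no more than lifting it by about $2h(H+t)/t$. The lifted function is a supersolution because the initial domain is a subgraph, so the inequality propagates up to the free boundary. This argument is in the spirit of the moving plane and sliding methods \cite{BN}, and it needs no regularity of the boundary. The resulting bound resembles those of B\'enilan and Crandall \cite{BC}, but their proof requires a homogeneity that \eqref{Muskat} lacks. For analyticity we use the idea, due to Alt \cite{Alt} in the dam problem, that monotonicity in one direction forces the free boundary to be locally Lipschitz.

\section{The Dirichlet-Neumann operator for rough graphs}\label{sec:DN}

\begin{nota}
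We write $X=(x,y)$ and $a^\pm=\max\{\pm a,0\}$. Periodic means $2\pi\Z^d$-periodic in $x$, and $\av{\cdot}$ is the mean over $\T^d=\R^d/2\pi\Z^d$. Measurable functions are redefined on null sets so that their essential bounds hold everywhere. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$. A measurable $f:\R^d\to\R$ is \emph{admissible} if it is bounded from below and is either periodic or bounded from above.
\end{nota}

\subsection{Elementary tools}
We use Kato's inequality \cite{Kato} in the following form: if $z,\varphi\in L^1_{\rm loc}$, $\Delta z\ge\varphi$, and $\varphi\ge0$ a.e.\ in $\{z>0\}$, then $z^+$ is subharmonic.

\begin{lemm}\label{lemm:Liouville}
Let $q\ge0$ be bounded and subharmonic in $\R^{d+1}$. If $q$ vanishes a.e.\ in a half-space, or a.e.\ outside $\Omega_f$ for some admissible $f$, then $q=0$.
\end{lemm}
\begin{proof}
There is $\theta>0$ such that the zero set of $q$ fills a fraction $\theta$ of all large balls about any given point. The mean value inequality gives $\sup q\le(1-\theta)\sup q$.
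\end{proof}

In particular, the maximum principle holds in half-spaces for subharmonic functions that are bounded from above.

\begin{lemm}\label{lemm:growth}
Let $w\ge0$ and $0\le\Delta w\le1$ in $\R^{d+1}$, and let $\rho=\dist(\cdot,\{w=0\})$. Then $w\le C\rho^2$ and $|\na w|\le C\rho$.
\end{lemm}
\begin{proof}
Let $w(X_0)=0$ and $r=|X-X_0|$. Since $w-|\cdot-X_0|^2/(2d+2)$ is superharmonic, the mean of $w$ over $B_{2r}(X_0)$ is at most $Cr^2$. Since $w$ is subharmonic, $w(X)$ is at most its mean over $B_r(X)\subset B_{2r}(X_0)$. This gives the first bound, and the second follows from the interior gradient estimate.
\end{proof}

\subsection{The pressure}
For admissible $f$, let $\cS_f$ be the set of subharmonic functions $q\ge0$ on $\R^{d+1}$ such that $q=0$ a.e.\ outside $\Omega_f$ and $q-y^-$ is bounded from above.

\begin{prop}\label{prop:pressure}
The set $\cS_f$ has a largest element $p_f$. It is harmonic in every open subset of $\Omega_f$, nonincreasing in $y$ and nondecreasing in $f$. Moreover, $p_{f+a}=p_f(\cdot-ae)$ for $a\in\R$, and $p_f\ge(\inf f-y)^+$.

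If $f\le M$, then $p_f\le(M-y)^+$. If $f$ is periodic and $f\le M$ on half of $\T^d$, then $p_f$ is periodic and $p_f\le(M-y)^++C$.
\end{prop}
\begin{proof}
Let $q\in\cS_f$ and $m=\sup_{y\ge M}q<\infty$. The maximum principle in $\{y<M\}$ gives $q\le m+(M-y)^+$. If $f\le M$, we apply this with $M+\eps$ in place of $M$, for which $m=0$. In the periodic case there is $R=R(d)$ such that the complement of $\Omega_f$ fills a fraction $c$ of every ball of radius $R$ centered in $\{y\ge M\}$. Then $m\le(1-c)(m+R)$, so $m\le C$.

Thus $\cS_f$ is locally uniformly bounded. It contains $(\inf f-y)^+$. The upper semicontinuous envelope of $\sup\cS_f$ is subharmonic and agrees a.e.\ with the supremum of a countable subfamily (Choquet's lemma, see \cite{AG}). It therefore belongs to $\cS_f$. The other assertions follow from maximality, using translations and Poisson modification in balls.
\end{proof}

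Let $\mu_f=\Delta p_f\ge0$ and $\pi(x,y)=x$. We define
\begin{equation}\label{def:G}
G(f)f=1-\pi_\#\mu_f.
\end{equation}
The measure $\pi_\#\mu_f$ is locally finite. For bounded $f$ this is because $\mu_f$ is supported in a strip. For periodic $f$ it has mean one, because $\av{p_f(\cdot,y)}$ is convex and differs from $y^-$ by a bounded function.

If $f$ is continuous, $\mu_f$ is carried by the graph of $f$. If $f$ is bounded and Lipschitz, then $p_f+y$ is the bounded harmonic extension of $f$, and $\mu_f$ is the measure $-N\cdot\na p_f\,dx$ on the graph, where $N=(-\na f,1)$. In this case \eqref{def:G} is the usual definition $G(f)f=N\cdot\na(p_f+y)$.

\subsection{Weak solutions}
By \eqref{Darcy}, the continuity equation for $\chi=\one_{\Omega_f}$ is $\p_t\chi=\Delta p_f+\p_y\chi$.

\begin{defi}\label{def:weak}
A weak solution on $[0,T)$ with data $f_0$ is a family of measurable functions $f(t)$, with $f(0)=f_0$, such that
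\begin{itemize}
\item[(i)] for $t>0$, $f(t)$ is admissible, and it is periodic if $f_0$ is;
\item[(ii)] $\chi=\one_{\Omega_f}$ belongs to $C([0,T);L^1_{\rm loc}(\R^{d+1}))$;
\item[(iii)] $p_f\in L^1_{\rm loc}(\R^{d+1}\times(0,T))$ and $\p_t\chi=\Delta p_f+\p_y\chi$ in the sense of distributions.
\end{itemize}
\end{defi}

From now on we work, as in \cite{AK}, with the height $F=f+t$ in the freely falling frame. The equation in (iii) and equation \eqref{Muskat} become, respectively,
\begin{equation}\label{eq:F}
\p_t\one_{\Omega_F}=\mu_F\qquad\text{and}\qquad \p_tF=\pi_\#\mu_F.
\end{equation}

\begin{lemm}\label{lemm:cont}
Let $f$ be bounded and continuous on $\R^d\times[0,T)$, with $p_f$ locally integrable. If $f$ solves \eqref{Muskat} in the sense of distributions, then it satisfies (ii) and (iii) of Definition \ref{def:weak}.
\end{lemm}
\begin{proof}
Property (ii) is clear. Let $\varphi\in C_c^\infty(\R^{d+1}\times(0,T))$ and $\Psi(x,y,t)=\int_{-\infty}^y\varphi(x,y',t)\,dy'$. Since $F$ is continuous and $\p_tF$ is a nonnegative measure, mollifying $F$ gives
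\[
\p_t[\Psi(x,F,t)]=(\p_t\Psi)(x,F,t)+\varphi(x,F,t)\,\p_tF.
\]
We integrate this identity. As $\mu_{F(t)}$ is carried by the graph of $F(t)$, the result is $\iint\one_{\Omega_F}\p_t\varphi+\iint\varphi\,d\mu_{F(t)}\,dt=0$.
\end{proof}

\section{The obstacle problem}\label{sec:obstacle}

This section constructs the flow for admissible data. For bounded data the construction is that of \cite{AK}. We give proofs because we also need unbounded graphs. The flat solution is
\[
W^t(y)=\tfrac12\big((t-y)^+\big)^2-\tfrac12(y^-)^2,\qquad (W^t)''=\one_{(0,t)}.
\]

Let $A\supset\{y<0\}$ be measurable, and let $g=1-\one_A$ and $t>0$. We call $\tilde w$ a \emph{supersolution} if $\Delta\tilde w\in L^\infty$, $\Delta\tilde w\le g$ and $\tilde w\ge ty^-$. Functions with bounded Laplacian are always identified with their $C^1$ representatives.

\begin{lemm}\label{lemm:least}
Assume that $A\subset\{y<H\}$, or that $A=\Omega_{f_0}$ with $f_0$ periodic. Then there is a least supersolution $w$. It satisfies $\Delta w=g\one_{\{w>0\}}$, and $w-ty^-$ is bounded.
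\end{lemm}
\begin{proof}
We first find a supersolution $\tilde w$ with $\tilde w-ty^-$ bounded. In the first case we take $W^t(y-H)$. In the second, choose $M\ge0$ such that $E=\{f_0\le M\}$ has $\theta=\av{\one_E}>0$. Solving $\Delta\tilde w=\one_{E\times(M,M+t/\theta)}$ by Fourier series in $x$ gives a solution with $\tilde w-ty^-$ bounded, and we add a large constant.

Let $w_R\ge0$ solve the classical obstacle problem $\Delta w_R=g\one_{\{w_R>0\}}$ in $B_R$, with boundary values $ty^-$ (see \cite{KS}). It is harmonic in $B_R\cap\{y<0\}$, so $w_R\ge ty^-$. For any supersolution $\tilde w$, Kato's inequality shows that $(w_R-\tilde w)^+$ is subharmonic, so $w_R\le\tilde w$. In the same way $w_R$ increases with $R$. Hence $w_R$ converges in $C^1_{\rm loc}$ to some $w$. The sets $\{w_R>0\}$ increase to $\{w>0\}$, so the equation passes to the limit.
\end{proof}

\begin{prop}\label{prop:obstacle}
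Let $f_0$ be admissible and $t>0$. There is a unique pair $(w^t,F(t))$, with $w^t\ge0$ and $F(t)\ge f_0$ admissible, such that
\begin{equation}\label{obstacle}
\Delta w^t=\one_{\{f_0<y<F(t)\}},\qquad w^t=0\ \text{ a.e.\ outside }\Omega_{F(t)},\qquad w^t-ty^-\in L^\infty.
\end{equation}
Moreover $\p_yw^t\le0$, and $F(t)=\max\{f_0,\eta^t\}$ with $\eta^t(x)=\sup\{y:w^t(x,y)>0\}$. If $f_0$ is periodic, then so is $F(t)$, and
\begin{equation}\label{mass}
\av{F(t)-f_0}=t.
\end{equation}
\end{prop}
\begin{proof}
After a vertical translation, $f_0\ge0$. Let $w^t$ be the least supersolution for $A=\Omega_{f_0}$. Since $g$ is nondecreasing in $y$, the function $w^t(\cdot-ae)$ is a supersolution for every $a>0$. Hence $\p_yw^t\le0$ and $\{w^t>0\}=\{y<\eta^t\}$, which gives \eqref{obstacle} with $F(t)=\max\{f_0,\eta^t\}$.

If $f_0\le H$, then $w^t\le W^t(y-H)$, so $F(t)\le H+t$. If $f_0$ is periodic, then so is $w^t$ by minimality. The convex function $\av{w^t(\cdot,y)}$ has slopes $-t$ and $0$ at $-\infty$ and $+\infty$. Integrating its second derivative gives \eqref{mass}, and in particular $F(t)$ is finite a.e. In both cases $F(t)$ is admissible.

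Let $(w,F)$ and $(\tilde w,\tilde F)$ be two solutions. A.e.\ in $\{w>\tilde w\}$ we have $w>0$, hence $\Delta w=g\ge\Delta\tilde w$. So $(w-\tilde w)^+$ is subharmonic, bounded, and zero a.e.\ outside $\Omega_F$. It vanishes by Lemma \ref{lemm:Liouville}. By symmetry $w=\tilde w$, and then $F=\tilde F$ a.e.
\end{proof}

We always use the representative $\max\{f_0,\eta^t\}$, and we set $S_tf_0=F(t)$, $F(0)=f_0$ and $w^0=0$. For $f_0=0$ the solution is $(W^t,t)$. By minimality, the function $w$ of Lemma \ref{lemm:least} therefore satisfies
\begin{equation}\label{flat}
w\ge W^t(y),\qquad\text{and}\qquad w\le W^t(y-H)\ \text{ if }A\subset\{y<H\}.
\end{equation}

\begin{prop}\label{prop:flow}
On admissible data, $S_t$ preserves order and commutes with translations in $x$ and with the addition of constants. It does not increase distances in $L^\infty$ nor, for periodic data, in $L^1(\T^d)$. The function $F(t)$ is nondecreasing in $t$, $F(t+h)=S_hF(t)$, and $F(t)\downarrow f_0$ a.e.\ as $t\downarrow0$. For $t\ge0$ and $h>0$,
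\begin{equation}\label{sandwich}
h\,p_{F(t)}\le w^{t+h}-w^t\le h\,p_{F(t+h)}\quad\text{in }\R^{d+1}.
\end{equation}
\end{prop}
\begin{proof}
The invariances follow from uniqueness. By minimality $w^t$, and hence $F(t)$, is nondecreasing in $f_0$ and in $t$. The $L^\infty$ contraction follows. For the $L^1$ contraction we argue as in \cite{CT}. We have $(S_tf_0-S_t\tilde f_0)^+\le S_t\max\{f_0,\tilde f_0\}-S_t\tilde f_0$, and by \eqref{mass} the right side has mean $\av{(f_0-\tilde f_0)^+}$.

The pair $(w^{t+h}-w^t,F(t+h))$ solves \eqref{obstacle} with data $F(t)$ and time $h$. So $F(t+h)=S_hF(t)$, and it suffices to prove \eqref{sandwich} for $t=0$. The upper bound holds because $w^h/h\in\cS_{F(h)}$. For the lower bound let $z=hp_{f_0}-w^h$. Then $\Delta z\ge-\Delta w^h$, which vanishes a.e.\ in $\Omega_{f_0}$, while $z\le0$ a.e.\ outside $\Omega_{f_0}$. Kato's inequality and Lemma \ref{lemm:Liouville} give $z\le0$ a.e. The inequality then holds everywhere, since $p_{f_0}$ is subharmonic and $w^h$ is continuous.

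Finally, $w^t\le tp_{F(1)}$ for $t\le1$. Hence $\Delta w^t\to0$ as $t\to0$ in the sense of distributions, that is, $F(t)\downarrow f_0$ a.e.
\end{proof}

Since $p_{F(s)}$ is monotone in $s$, \eqref{sandwich} implies $w^t=\int_0^tp_{F(s)}\,ds$.

\section{Quantitative bound for the velocity}\label{sec:velocity}

In this section $f_0$ is admissible, $\inf f_0=0$, and $v^t=-\p_yw^t\ge0$. We first record that
\begin{equation}\label{Lambda}
p_{F(t)}\le\Lambda(t)+y^-
\end{equation}
for an affine function $\Lambda(t)\ge t$. If $f_0\le H$, Proposition \ref{prop:pressure} gives $\Lambda(t)=H+t$. If $f_0$ is periodic and $f_0\le M$ on three quarters of $\T^d$, then \eqref{mass} shows that $F(t)\le M+4t$ on half of $\T^d$. We can then take $\Lambda(t)=M+4t+C$.

\subsection{Reflection and sliding}

\begin{lemm}\label{lemm:reflection}
We have $v^t\ge t/2$ in $\{y\le0\}$.
\end{lemm}
\begin{proof}
Fix $\lambda\le0$ and consider, for $y\ge\lambda$,
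\[
z(x,y)=w^t(x,y)-w^t(x,2\lambda-y)+t(y-\lambda).
\]
The first term is subharmonic. The second is harmonic, because $\Delta w^t=0$ in $\{y<0\}$. Since $w^t-ty^-$ is bounded, so is $z$. As $z=0$ on $\{y=\lambda\}$, the maximum principle gives $z\le0$. Therefore $0\ge\p_yz(x,\lambda)=t-2v^t(x,\lambda)$.
\end{proof}

\begin{lemm}\label{lemm:sliding}
Let $t,h,a>0$, and let $b\le F(t)$ be a bounded continuous function such that
\begin{equation}\label{criterion}
h\,p_{F(t+h)}(x,b(x))\le\int_{b(x)-a}^{b(x)}v^t(x,y)\,dy\quad\forall x\in\R^d.
\end{equation}
Then $w^{t+h}\le w^t(\cdot-ae)$ in $\{y\ge b(x)\}$, and $F(t+h)\le F(t)+a$.
\end{lemm}
\begin{proof}
Let $z=w^{t+h}-w^t(\cdot-ae)$. By \eqref{sandwich} and \eqref{criterion}, $z\le0$ on the graph of $b$. In $\{z>0\}$ we have $w^{t+h}>0$, so
\[
\Delta w^{t+h}=g\ge g(\cdot-ae)\ge\Delta w^t(\cdot-ae)\quad\text{a.e.}
\]
Thus $z^+\one_{\{y>b\}}$ is continuous, bounded and subharmonic, and it vanishes in a half-space. By Lemma \ref{lemm:Liouville} it is zero. In particular $w^{t+h}(x,y)=0$ for $y\ge F(x,t)+a$.
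\end{proof}

\begin{prop}\label{prop:speed}
For all $t,h>0$, the pressure $p_{F(t)}$ is Lipschitz on $\R^{d+1}$, and
\begin{equation}\label{speed}
0\le F(t+h)-F(t)\le\frac{2h\Lambda(t+h)}{t},\qquad \|\na p_{F(t)}\|_{L^\infty}\le C\frac{\Lambda(t)}{t}.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{Lambda} and Lemma \ref{lemm:reflection}, condition \eqref{criterion} holds with $b=0$ and $a=2h\Lambda(t+h)/t$. This proves the first estimate. Together with \eqref{sandwich}, it also gives $hp_{F(t)}\le w^t(\cdot-ae)-w^t$ in $\{y\ge0\}$. Dividing by $h$ and letting $h\to0$, we obtain
\[
p_{F(t)}\le\frac{2\Lambda(t)}{t}\,v^t\quad\text{in }\{y\ge0\}.
\]

Let $\rho=\dist(\cdot,\{w^t=0\})$. By Lemma \ref{lemm:growth}, $p_{F(t)}\le C\rho\Lambda(t)/t$ in $\{y\ge0\}$. The same bound holds for $y<0$ by \eqref{Lambda}, because there $\rho\ge t+|y|$ by \eqref{flat}. So $p_{F(t)}$ is continuous and vanishes on $\{w^t=0\}$. In the open set $\{w^t>0\}\subset\Omega_{F(t)}$ it is harmonic and nonnegative, hence $|\na p_{F(t)}|\le Cp_{F(t)}/\rho$.
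\end{proof}

\subsection{The equation at every positive time}

\begin{prop}\label{prop:strong}
For every $t>0$, the quotients $h^{-1}(F(t+h)-F(t))$ converge weakly* in $L^\infty$ as $h\to0$. The limit $\p_tF(t)$ is weakly* continuous in $t$, and
\begin{equation}\label{density}
\int\varphi\,d\mu_{F(t)}=\int_{\R^d}\varphi(x,F(x,t))\,\p_tF(x,t)\,dx\quad\forall\varphi\in C_c^\infty(\R^{d+1}).
\end{equation}
In particular, both equations in \eqref{eq:F} hold.
\end{prop}
\begin{proof}
If $F(t)\le F(s)\le F(t)+a$, then $p_{F(t)}\le p_{F(s)}\le p_{F(t)}(\cdot-ae)$. By \eqref{speed}, the map $t\mapsto p_{F(t)}$ is therefore continuous on $(0,\infty)$ for the uniform distance. Then \eqref{sandwich} shows that $h^{-1}(w^{t+h}-w^t)\to p_{F(t)}$ uniformly. By \eqref{obstacle} and \eqref{speed},
\begin{align*}
\int\frac{w^{t+h}-w^t}{h}\,\Delta\varphi\,dX&=\int_{\R^d}\frac1h\int_{F(x,t)}^{F(x,t+h)}\varphi\,dy\,dx\\
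&=\int_{\R^d}\varphi(x,F(x,t))\frac{F(x,t+h)-F(x,t)}{h}\,dx+O(h).
\end{align*}
The quotients are bounded, and each of their weak* limit points satisfies \eqref{density}. That identity determines the limit as the density of $\pi_\#\mu_{F(t)}$, so the whole family converges. Continuity in $t$ follows in the same way, by passing to the limit in \eqref{density}. The first equation in \eqref{eq:F} is the time derivative of \eqref{obstacle}.
\end{proof}

\begin{prop}\label{prop:twelve}
If $0\le f_0\le H$, then $\p_tF\le1+12H/t$.
\end{prop}
\begin{proof}
For $t\le8H$, \eqref{speed} gives $\p_tF\le2+2H/t\le1+10H/t$.

Let $t>8H$. By \eqref{flat}, the function $z=w^t-W^t$ is harmonic in $\{H<y<t\}$, and $0\le z\le Ht$ there. The maximum principle in the strip $\{0<s<t/4\}$ gives
\[
z(x,t/2+s)-z(x,t/2-s)\le4Hs.
\]
Hence $\p_yz\le2H$ and $v^t\ge t/2-2H$ on $\{y=t/2\}$. Note that $v^t$ is uniformly continuous near this plane, and that $p_{F(t+h)}\le t/2+H+h$ on it. So for any $V>(t+2H)/(t-4H)$ and all small $h$, Lemma \ref{lemm:sliding} applies with $b=t/2$ and $a=Vh$. We conclude that $\p_tF\le1+6H/(t-4H)\le1+12H/t$.
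\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

We need one more estimate. It says that deep crevasses of small volume are filled at once.

\begin{lemm}\label{lemm:fill}
Let $f_0$ be periodic and admissible. If $\av{(m-f_0)^+}\le t/2$, then $S_tf_0\ge m-C/t$.
\end{lemm}
\begin{proof}
Let $\bar w(y)=\av{w^t(\cdot,y)}$. By \eqref{obstacle}, for $y\le m$ we have $\bar w'(y)\le-t+\av{(y-f_0)^+}\le-t/2$. Hence $\bar w(y)\ge t(m-y)/2$. If $w^t$ vanishes at some point of height $y$, then $\bar w(y)\le C$ by Lemma \ref{lemm:growth} and periodicity. This forces $y\ge m-2C/t$.
\end{proof}

{\bf Step 1: Admissible data.} Set $f(t)=S_tf_0-t$. By Propositions \ref{prop:flow}, \ref{prop:speed} and \ref{prop:strong}, this is a global weak solution with properties (i) and (iii). Here we use that $\Lambda(t)/t$ is bounded for $t\ge t_0$. Property (ii) follows from Proposition \ref{prop:twelve} and \eqref{speed} with $\Lambda(t)=\osc f_0+t$.

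{\bf Step 2: Data unbounded from below.} Let $f_0$ be periodic with $f_0^-\in L^1(\T^d)$, and set $f_0^n=\max\{f_0,-n\}$. The functions $S_tf_0^n$ decrease as $n\to\infty$ to a limit $F(t)\ge f_0$.

Given $t>0$, choose $m$ with $\av{(m-f_0)^+}\le t/2$. Lemma \ref{lemm:fill} applies to every $f_0^n$, so $F(t)\ge m-C/t$. Thus $F(t)$ is admissible. By the $L^1$ contraction,
\[
\av{S_tf_0^n-F(t)}\le\av{f_0^n-f_0}\to0.
\]
It follows that $\av{F(t)-f_0}=t$ and that $F(t+h)=S_hF(t)$ for $t>0$. Applying Step 1 from arbitrarily small positive times, we see that $F-t$ is a weak solution with data $f_0$ and that it satisfies (i). Property (iii) passes to the limit, since truncation does not increase distances.

{\bf Step 3: Uniqueness and necessity.} Let $f$ be any weak solution on $[0,T)$. Since $\mu_F\ge0$, equation \eqref{eq:F} shows that $F$ is nondecreasing in $t$. Let $0<s<t<T$ and $w=\int_s^tp_{F(r)}\,dr$. Then
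\[
(t-s)p_{F(s)}\le w\le(t-s)p_{F(t)},\qquad \Delta w=\one_{\{F(s)<y<F(t)\}}.
\]
So $(w,F(t))$ solves \eqref{obstacle} with data $F(s)$ and time $t-s$. By Proposition \ref{prop:obstacle}, $F(t)=S_{t-s}F(s)$. If $f_0$ is admissible, the argument also applies with $s=0$, and uniqueness follows.

Now let $f_0$ be any periodic measurable function. By \eqref{mass}, $\av{F(t)-F(s)}=t-s$. Since $F(s)\downarrow f_0$ a.e., monotone convergence gives $\av{F(t)-f_0}=t$. As $F(t)$ is bounded from below, necessarily $f_0^-\in L^1(\T^d)$. Finally, two solutions with data $f_0$ satisfy
\[
\av{|F(t)-\tilde F(t)|}\le\av{|F(s)-\tilde F(s)|}\le2s
\]
for all $s\in(0,t)$, so they coincide. \qed

\begin{rema}\label{rema:sharp}
Let $f_0=0$ on a periodic set $E$ with $\av{\one_E}=\eps$, and $f_0=H$ elsewhere. By \eqref{mass}, the mean of $F(\eps H/2)$ over $E$ is at most $H/2$. By Lemma \ref{lemm:fill}, $F(2\eps H)\ge3H/4$ if $\eps H^2$ is large. Hence at some time $t\in[\eps H/2,2\eps H]$,
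\[
\|\p_tF(t)\|_{L^\infty}\ge\frac1{6\eps}\ge\frac{H}{12t}.
\]
Since $\eps$ is arbitrarily small, the order $H/t$ in \eqref{mainbound} is optimal.
\end{rema}

\section{Regularity of the free boundary}\label{sec:reg}

\subsection{Monotone solutions of the obstacle problem}
We rely on two classical theorems. Let $w\ge0$ solve $\Delta w=\one_{\{w>0\}}$ and satisfy $|\na_xw|\le-K\p_yw$ in a ball of radius $r$. Then the free boundary is a $K$-Lipschitz graph. First, in the concentric ball of radius $r/2$ it is $C^{1,\gamma}$, with $\gamma$ and the bound depending only on $d$, $K$ and $r$ \cite{AC,Caf}. Second, it is real analytic \cite{KN}.

The following statement goes back to Alt \cite{Alt}. The barrier in the proof is the one used in \cite{Caf}.

\begin{prop}\label{prop:Alt}
Let $b$ be continuous and $D=\{y>b(x)\}$. Let $w\ge0$ satisfy $\Delta w=\one_{\{w>0\}}$ and $\p_yw\le0$ in $D$, and let $w=0$ for large $y$. Then near each $X_0\in D\cap\p\{w>0\}$, the set $\{w>0\}$ is the subgraph of a real analytic function.
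\end{prop}
\begin{proof}
The function $v=-\p_yw\ge0$ is harmonic in $D\cap\{w>0\}$. If it vanished at a point $X$ of this set, it would vanish on the vertical segment from $X$ up to the first zero of $w$. This would give $w(X)=0$. So $v>0$ in $D\cap\{w>0\}$.

Take $\overline{B_{2r}(X_0)}\subset D$ and $\eps=r^2/(8d+8)$. The points of this closed ball where $|\na w|+w\ge\eps$ form a compact subset of $\{w>0\}$. Hence there is $K$ such that, for all $\xi\in\R^d$ with $|\xi|\le1$,
\begin{equation}\label{almost}
z:=Kv-\xi\cdot\na_xw-w\ge-\eps\quad\text{in }B_{2r}(X_0).
\end{equation}

We claim that the weaker bound $z\ge-2\eps$ in $B_{2r}(X_0)$ already implies $z\ge0$ in $B_r(X_0)$. Suppose that $z(X_1)<0$ for some $X_1\in B_r(X_0)$. Then $w(X_1)>0$. The function $z+|X-X_1|^2/(2d+2)$ is harmonic in $B_r(X_1)\cap\{w>0\}$. It is nonnegative on the boundary of this set, because $z=0$ where $w=0$, and because $r^2/(2d+2)>2\eps$. Yet it is negative at $X_1$, a contradiction.

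Thus $|\na_xw|\le Kv$ in $B_r(X_0)$. The free boundary is therefore an analytic hypersurface. Being a $K$-Lipschitz graph, it has no vertical tangent plane, so it is the graph of an analytic function.
\end{proof}

\subsection{Proof of Theorem \ref{theo:reg}}\ 

{\bf Step 1: Continuity.} If $f_0(\cdot+\xi)\le f_0+a$, then $w^t(x+\xi,y)\le w^t(x,y-a)$ everywhere. So $\eta^t$ and $F(t)$ inherit the modulus of continuity of $f_0$. Together with \eqref{speed} and the convergence $F(t)\downarrow f_0$, this shows that $F$ is continuous on $\R^d\times[0,\infty)$. Define
\[
\tau(x)=\sup\{t\ge0:\ F(x,t)=f_0(x)\}.
\]
Since $F(t)\ge\inf f_0+t$, we have $\tau(x)\le f_0(x)-\inf f_0$. The set $\{t>\tau(x)\}=\{F>f_0\}$ is open.

{\bf Step 2: After the waiting time.} Let $t_0>\tau(x_0)$ and $X_0=(x_0,F(x_0,t_0))$. Proposition \ref{prop:Alt} with $b=f_0$ shows that $F(t_0)$ is analytic near $x_0$.

As $t\to t_0$ we have $w^t\to w^{t_0}$ in $C^1_{\rm loc}$, by \eqref{sandwich} and the bound on the Laplacians. So for $t$ near $t_0$, \eqref{almost} holds for $w^t$ with the same $K$ and with $2\eps$ in place of $\eps$. It follows that $F(t)$ is bounded in $C^{1,\gamma}$ near $x_0$, uniformly in $t$. The boundary Schauder estimate then bounds $p_{F(t)}$ in $C^{1,\gamma}$ up to the graph, near $X_0$.

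By \eqref{density}, $\p_tF=-N\cdot\na p_{F(t)}|_{y=F}$ near $x_0$. Thus $\p_tF$ and $\na F$ are equicontinuous in $x$. They are also weakly continuous in $t$, hence jointly continuous. This proves (ii).

{\bf Step 3: Before the waiting time.} Let $0\le t<t'<\tau(x_0)$ and $X_0=(x_0,f_0(x_0))$. Then $w^{t'}(X_0)=0$. By \eqref{sandwich} and Lemma \ref{lemm:growth},
\begin{equation}\label{quadratic}
0\le p_{F(t)}(X)\le\frac{C|X-X_0|^2}{t'-t}.
\end{equation}
In particular $\na p_{F(t)}(X_0)=0$.

Suppose that $F(t)$ is differentiable at $x_0$. Then near $X_0$, and apart from $X_0$ itself, $\Omega_{F(t)}$ contains closed circular cones with vertex $X_0$ that are as close to a half-space as we wish. Choose one whose positive homogeneous harmonic function $q$, vanishing on the boundary, has degree less than $2$. Since $p_{F(t)}$ is positive and harmonic in $\Omega_{F(t)}$, the maximum principle bounds it from below by a positive multiple of $q$ near $X_0$. This contradicts \eqref{quadratic} and proves (i). That wide corners cannot wait is the mechanism found in \cite{KLV,CK,AK}.

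{\bf Step 4: Viscosity solutions.} Assume first that $f_0$ is smooth. Then $\tau\equiv0$ by (i), so $f$ is a classical solution for $t>0$. Suppose that a test function $\psi$ touches $f$ from above at $(x_0,t_0)$. At time $t_0$ we have $p_f\le p_\psi$, and both vanish at the contact point. Comparing normal derivatives there gives
\[
\p_t\psi\le\p_tf=-G(f)f\le-G(\psi)\psi.
\]
Contact from below is symmetric, so $f$ is the viscosity solution.

A general $f_0$ is the uniform limit of its mollifications. Viscosity solutions obey the comparison principle \cite{DGN,STT}, so they depend on the data in a $1$-Lipschitz way in $L^\infty$. By Theorem \ref{theo:main}(iii) so does $f$. Hence the two solutions agree. \qed

\subsection{Proof of Theorem \ref{theo:time}}
Let $\{y<0\}\subset A\subset\{y<H\}$ and $t>H$. The variational solution is the function $w$ of Lemma \ref{lemm:least}, and its fluid domain is $\{w>0\}-te$. We only use the equation for $w$ and the bounds \eqref{flat}.

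The domain is known to be a subgraph at such times \cite{AK}, and we include a short proof. For $\lambda\ge H$, let $z(x,y)=w(x,y)-w(x,2\lambda-y)$ in $\{y\ge\lambda\}$. Where $z>0$, the first term has Laplacian $1$ and the second has Laplacian at most $1$. So $z^+$ is bounded and subharmonic, and it vanishes on $\{y=\lambda\}$. Therefore $z\le0$, and $\p_yw\le0$ in $\{y\ge H\}$.

By \eqref{flat}, $w>0$ for $y<t$ and $w=0$ for $y\ge t+H$. Hence $\{w>0\}$ is a subgraph whose boundary lies in $\{y>H\}$. Proposition \ref{prop:Alt} with $b=H$ shows that it is the subgraph of an analytic function. The statement for $f_0\in L^\infty$ is the case $A=\Omega_{f_0-\inf f_0}$.

For the converse, fix $t<t'<H$ and consider the spikes
\[
f_0=\big(H-\eps^{-1}\dist(x,2\pi\Z^d)\big)^+.
\]
We have $0\le F(t')-t'\le H$, and \eqref{mass} gives $\av{F(t')-t'}=\av{f_0}$. So for $y\ge t'$, integrating \eqref{obstacle} twice,
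\[
\av{w^{t'}(\cdot,y)}\le\tfrac12\av{(F(t')-t')^2}\le\tfrac12H\av{f_0}\to0\quad\text{as }\eps\to0.
\]
Let $X_0=(0,H)$ and $r<\min\{H-t',\pi\}$. Since $w^{t'}$ is subharmonic, it tends to $0$ uniformly on $\overline{B_r(X_0)}$.

Choose $\Phi$ homogeneous of degree $2$ in $X-X_0$, smooth and positive away from $X_0$, and equal to $(H-y)^2-|x|^2$ in the cone $\{2|x|\le H-y\}$. Multiply it by a small constant so that $\Delta\Phi\le1$. In the cone, $\Delta\Phi\le0$. For $\eps\le1/2$ the cone contains $\Omega_{f_0}\cap B_r(X_0)$, so $\Delta\Phi\le g$ in $B_r(X_0)$. For small $\eps$ we have $w^{t'}\le\Phi$ on $\p B_r(X_0)$, and hence in $B_r(X_0)$. Thus $w^{t'}(X_0)=0$ and $\tau(0)\ge t'>t$. Theorem \ref{theo:reg}(i) finishes the proof. \qed

\section{Proof of Theorem \ref{theo:Lip}}\label{sec:Lip}

In this section constants may depend on $d$ and $L$. Let $\mathcal C=\{y<L|x|\}$. We use three standard consequences of the Carleson and boundary Harnack estimates in Lipschitz domains (see \cite[Chapter 11]{CS}).
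\begin{itemize}
\item[(a)] If $0\le q\le1$ is continuous and subharmonic in $B_1$ and vanishes outside $\mathcal C$, then $q(X)\le C|X|^\alpha$.
\item[(b)] If $q$ is positive and harmonic in $\mathcal C\cap B_1$ and vanishes on $\p\mathcal C$, then $q(0,-r)\ge c_qr^\alpha$ for small $r$, with $c_q>0$.
\item[(c)] If $f$ is bounded and $L$-Lipschitz, then $p_f(x,y)\le-C(f(x)-y)\,\p_yp_f(x,y)$ in $\Omega_f$.
\end{itemize}
For (c), note that boundary H\"older continuity gives $p_f\le p_f(x,y)/2$ at height $f(x)-c(f(x)-y)$ above $x$. One then applies the mean value theorem and Harnack's inequality to $-\p_yp_f\ge0$.

Normalize $\inf f_0=0$ and fix $t>0$. Set $\ell=\osc f_0+t$ and $\delta=\sup(F(t)-f_0)\in(0,\ell]$. Every $F(s)$ is $L$-Lipschitz.

{\bf Step 1: The displacement.} Pick $x_0$ with $F(x_0,t)-f_0(x_0)\ge\delta/2$, and let $X_0=(x_0,F(x_0,t))$ and $r=\delta/(2+2L)$. The ball $B_r(X_0)$ lies above the graph of $f_0$. By the nondegeneracy of the obstacle problem \cite{Caf}, $\sup_{B_r(X_0)}w^t\ge r^2/(2d+2)$.

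On the other hand, $p_{F(t)}$ is at most $2\ell$ in $B_\ell(X_0)$ and vanishes outside $X_0+\mathcal C$. By \eqref{sandwich} and (a), $w^t\le tp_{F(t)}\le Ct\ell^{1-\alpha}\delta^\alpha$ in $B_r(X_0)$. Therefore $\delta^{2-\alpha}\le Ct\ell^{1-\alpha}$, that is,
\begin{equation}\label{displacement}
\delta\le Ct\,(\ell/t)^\beta.
\end{equation}

{\bf Step 2: The speed.} Let $b=f_0-\delta$, and let $h>0$ be so small that $F(t+h)\le F(t)+\delta$. Take $0\le s\le t$ and $b(x)-\delta\le y\le b(x)$. The points $(x,y)$ and $(x,b(x)-2\delta)$ lie below the graph of $F(s)$, at vertical distances between $\delta$ and $4\delta$. Since $F(t+h)\le F(s)+2\delta$, Harnack's inequality and (c) give
\[
p_{F(t+h)}(x,b(x))\le p_{F(s)}(x,b(x)-2\delta)\le Cp_{F(s)}(x,y)\le-C\delta\,\p_yp_{F(s)}(x,y).
\]
Integrating over $s\in(0,t)$ yields $t\,p_{F(t+h)}(x,b(x))\le C\delta\,v^t(x,y)$. So for small $h$, Lemma \ref{lemm:sliding} applies with $a=C\delta h/t$. Hence $0\le\p_tF(t)\le C\delta/t$, and \eqref{displacement} gives the stated bound.

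{\bf Step 3: Optimality.} Let $f_0=L\dist(x,2\pi\Z^d)$. By (b), \eqref{sandwich} and Lemma \ref{lemm:growth}, for small $r$ we have
\[
ct\,r^\alpha\le t\,p_{f_0}(0,-r)\le w^t(0,-r)\le C\big(r^2+F(0,t)^2\big).
\]
Taking $r$ to be a small multiple of $t^{1/(2-\alpha)}$ gives $F(0,t)\ge ct^{1-\beta}$ for small $t$. Since $F(0,t)\le\int_0^t\|\p_sF(s)\|_{L^\infty}\,ds$, no exponent smaller than $\beta$ is possible.

For $d=1$ the cone $\mathcal C$ has opening $\pi+2\arctan L$. Thus $\alpha=\pi/(\pi+2\arctan L)$, which gives the stated value of $\beta$. \qed

\end{document}
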